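\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\title[Inelastic 2-soliton collision at all speeds]{Inelastic 2-soliton collision at all speeds for gKdV equations with general nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
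\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\begin{abstract}
We consider the collision of two stable solitons of the generalized Korteweg-de Vries equation with a smooth nonlinearity $f$. We prove that if $f^{(4)}$ does not change sign on the range of the faster soliton, then the collision can be elastic only when $f$ coincides on that range with a KdV, mKdV or Gardner nonlinearity. One change of sign, in a prescribed direction, is also allowed. There is no restriction on the sizes of the solitons, on their signs or on the ratio of their speeds, and there are no exceptional speeds. In particular, for smooth $f$, the classification obtained by Mu\~noz for $0<c_2\ll c_1\ll1$ holds for all $0<c_2<c_1<c_0(f)$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper is concerned with the generalized Korteweg-de Vries equation (gKdV)
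\be\label{gKdV}
u_t+(u_{xx}+f(u))_x=0,\qquad (t,x)\in\R\times\R .
\ee
For $f(s)=as^2+bs^3$, that is, for the KdV, mKdV and Gardner equations, \eqref{gKdV} is completely integrable. Explicit formulas then show that two solitons cross each other and suffer only a shift \cite{Miura,Wa}. Such a collision is called \emph{elastic}. One expects elastic collisions to occur for no other nonlinearity. Our purpose is to prove this for every pair of speeds, under a sign condition on $f$ which involves no small parameter.

\subsection{Setting and hypothesis}
We assume throughout that
\be\label{surf}
f\in C^\infty(\R),\qquad f(0)=f'(0)=0,
\ee
and we write $F(s):=\int_0^sf$. Solutions are those given by the Cauchy theory in $H^1(\R)$, see \cite{KPV}. On compact time intervals they are limits in $C_tH^1$ of smooth solutions, and they conserve
$$
M(u):=\frac12\int_\R u^2,\qquad E(u):=\int_\R\Big(\frac12u_x^2-F(u)\Big).
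$$

A \emph{soliton} of speed $c>0$ is a nonzero even solution $Q\in H^1(\R)$ of $Q''+f(Q)=cQ$. It may be positive or negative. The function $|Q|$ has negative derivative on $(0,\infty)$, it decays like $e^{-\sqrt c|y|}$, and $Q'^2=cQ^2-2F(Q)$. Moreover $Q$ belongs to a smooth local family of solitons parametrized by the speed, whose derivative we denote by $\Lambda Q$. With $L:=-\partial_y^2+c-f'(Q)$ one has $LQ'=0$ and $L\Lambda Q=-Q$. As in \cite{MM2,Mu}, we deal with solitons that are \emph{stable} in the sense that
\be\label{stab}
\int_\R Q\,\Lambda Q>0 .
\ee
By Weinstein \cite{We}, this implies that for all $v\in H^1(\R)$,
\be\label{coer}
(Lv,v)\ge \frac1C\|v\|_{H^1}^2-C(v,Q)^2-C(v,Q')^2 .
\ee

\begin{defn}\label{pure}
Let $c_1>c_2>0$. A global solution $u$ of \eqref{gKdV} is a \emph{pure 2-soliton of speeds $c_1,c_2$} if there are stable solitons $Q_j^\pm$ of speed $c_j$ and functions $\rho_j(t)$, $j=1,2$, such that as $t\to\pm\infty$,
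$$
\big\|u(t)-Q_1^\pm(\cdot-\rho_1(t))-Q_2^\pm(\cdot-\rho_2(t))\big\|_{H^1}\to0,\qquad \rho_1(t)-\rho_2(t)\to\pm\infty .
$$
\end{defn}

\subsection{Previous results on 2-soliton collision in non-integrable cases}
For $f(s)=s^4$, Martel and Merle proved that there is no pure 2-soliton when $c_2/c_1$ is small \cite{MM1}, when it is close to $1$ \cite{MM3}, and when it is larger than $3/4$ \cite{MM4}. Very recently, Liu and Yang \cite{LY} covered all ratios. The last step of their proof depends on the explicit form of the quartic soliton. They leave other nonlinearities open, and they single out $f(s)=s^3+\ve s^5$, see \cite[Section 1.3]{LY}.

For general $f$ and $c_2\ll c_1$, the two solitons survive the collision \cite{MM2}. Whether this collision is elastic was decided for small solitons by Mu\~noz.

\begin{thm}[Mu\~noz \cite{Mu}]\label{Munoz}
Let $f\in C^{p+1}(\R)$ satisfy $f(s)=s^m+o(s^m)$ at $0$, with $m=2$ or $3$, and $f^{(p)}(0)\ne0$ for some $p\ge4$. Then \eqref{gKdV} has no pure 2-soliton with $0<c_2\ll c_1\ll1$.
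\end{thm}

More precisely, take $p$ minimal and let $\ve:=\frac1{p!}f^{(p)}(0)c_1^{(p-m)/(m-1)}$. The proof in \cite{Mu} needs $\ve$ small and $c_2/c_1\le|\ve|^{m-1+1/25}$. It is asked there whether the second condition can be relaxed. It is also suggested that a pure 2-soliton might exist for some large value of $\ve$.

\subsection{Main results}
We measure the distance of $f$ from the integrable nonlinearities by the function
\be\label{qf}
q_f(s):=f'(s)-\frac{6f(s)}{s}+\frac{12F(s)}{s^2}.
\ee
A direct computation gives
\be\label{qf2}
(s^2q_f)'''=s^2f^{(4)},\qquad q_f(s)=O(s^3),\qquad q_{s^p}(s)=\frac{(p-2)(p-3)}{p+1}\,s^{p-1}.
\ee
Hence $q_f$ vanishes between $0$ and $A$ if and only if $f(s)=as^2+bs^3$ there.

\begin{thm}[Non-existence of pure 2-solitons at all speeds]\label{MAIN}
Let $f$ satisfy \eqref{surf}, let $Q$ be a stable soliton of speed $c_1$, and put $A:=Q(0)$. Suppose that for some $\theta_0\in[0,1]$,
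\be\label{H}
q_f(\theta A)\ge0\ \text{ for }0<\theta<\theta_0,\qquad q_f(\theta A)\le0\ \text{ for }\theta_0<\theta<1 .
\ee
If for some $c_2\in(0,c_1)$ there is a pure 2-soliton of speeds $c_1,c_2$ with $Q_1^-=Q$ or $Q_1^+=Q$, then there are $a,b\in\R$ such that $f(s)=as^2+bs^3$ for all $s$ between $0$ and $A$.
\end{thm}

\begin{rem}\label{remsign}
If a function on $(0,1)$ has the sign pattern in \eqref{H}, then so does its primitive vanishing at $0$, with another $\theta_0$. By \eqref{qf2}, condition \eqref{H} therefore holds whenever $Af^{(4)}(\theta A)$ has this pattern. In particular it holds \emph{whenever $f^{(4)}$ does not change sign between $0$ and $A$.}
\end{rem}

The first consequence is that Theorem \ref{Munoz} needs no condition on the ratio of the speeds.

\begin{cor}[Small solitons, arbitrary ratio]\label{SMALL}
Let $f\in C^\infty(\R)$ satisfy $f(s)=s^m+o(s^m)$ at $0$, with $m=2,3$ or $4$, and $f^{(p)}(0)\ne0$ for some $p\ge4$. There is $c_0=c_0(f)>0$ such that, for all $0<c_2<c_1<c_0$, no pure 2-soliton of speeds $c_1,c_2$ is formed by positive solitons.

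The same holds if $f^{(4)}$ vanishes to infinite order at $0$, provided it does not change sign on some interval $(0,s_0)$ and does not vanish identically on any such interval.
\end{cor}

The second assertion covers nonlinearities such as $s^2+e^{-1/s^2}$, which are left aside in \cite{Mu}. For the model nonlinearities of \cite{Mu}, the smallness of $\ve$ can be dropped as well.

\begin{cor}[Arbitrary sizes]\label{MODEL}
Let $f(s)=as^2+bs^3+\ve s^p$, with $a,b\in\R$, $\ve\neq0$ and $p\ge4$ an integer. Then \eqref{gKdV} has no pure 2-soliton. For $f(s)=s^p-s^r$, with integers $4\le p<r$, there is no pure 2-soliton whose fast soliton is positive.
\end{cor}

\begin{rem}
Definition \ref{pure} asks for the same speeds at both ends. This is automatic if the four solitons lie on one branch of stable solitons. Indeed $dE/dM=-c$ along the branch, so $E$ is a strictly concave function of $M$, and the total mass and energy determine the two speeds. If $f$ is odd, the signs of the solitons play no role in this argument.

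For $f(s)=s^3+\ve s^5$ the solitons form, up to sign, a single branch. It is stable, because $\int Q^2=\sqrt{3/\ve}\,\arctan(4\sqrt{\ve c/3})$ for $\ve>0$, and the same formula holds with $|\ve|$ and $\operatorname{artanh}$ for $\ve<0$. Thus Corollary \ref{MODEL} settles the example proposed in \cite{LY}. For $f(s)=s^4$ it gives back \cite[Theorem 1.1]{LY}.
\end{rem}

\begin{rem}[Comments on the assumptions]
We do not know whether \eqref{H} can be removed, so the classification of arbitrary nonlinearities at arbitrary speeds is still open. Hypothesis \eqref{H} is used only in Proposition \ref{rigid}. For the small solitons of Corollary \ref{SMALL}, the only non-integrable case left is that of $f^{(4)}$ changing sign infinitely often near $0$. Unlike \cite{Mu}, we need $f\in C^\infty$, and we do not estimate the size of the residue.
\end{rem}

\subsection{Sketch of the proof}
We do not follow the solution through the collision. Instead we compare the spatial tails imposed by its behavior at $t=+\infty$ and at $t=-\infty$. This idea is due to Martel and Merle \cite{MM4}. Liu and Yang \cite{LY} showed that a tail hidden below that of the slow soliton can still be detected by its rate of decay in time.

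The tail of the slow soliton, when it passes through the fast soliton $Q$, excites two other exponential modes, one on each side of $Q$. The mode on the outer side is the one used in \cite{MM4,LY}. By expanding the solution to all orders, we show that for a pure 2-soliton \emph{both} modes vanish. We then say that $Q$ is transparent. Next, the substitution $Q\mapsto1/Q$ transforms the linearized equation around $Q$ into a third order equation with potential $q_f(Q)$. In the integrable cases this equation has constant coefficients. Finally, a chain of comparison arguments shows that transparency and \eqref{H} force $q_f(Q)\equiv0$.

The expansion is constructed in Section \ref{sec2}, and the tails are compared in Section \ref{sec3}. Section \ref{sec4} contains the analysis of the linearized equation, and Section \ref{sec5} the proof of the main results. Two energy arguments of a known type are given in Appendix \ref{app}. Below, $C$ and $\ga$ denote positive constants that may change from line to line.

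\section{Construction of an approximate 2-soliton solution to all orders}\label{sec2}

Fix stable solitons $Q_1,Q_2$ of speeds $c_1>c_2$, and put
$$
k_j:=\sqrt{c_j},\qquad d:=c_1-c_2,\qquad y_j:=x-c_jt,\qquad R_j:=Q_j(y_j),
$$
so that $y_2=y_1+dt$. We write
$$
S[U]:=U_t+(U_{xx}+f(U))_x,\qquad \cL_jv:=v_t+(v_{xx}+f'(R_j)v)_x .
$$
A pure 2-soliton is bounded. We may therefore modify $f$ away from its range, and we assume from now on that $f$ has compact support.

\subsection{A model problem}
We call $V\in C^\infty(\R,\mathbb C)$ \emph{expandable} if at each of the two ends of $\R$ it has an asymptotic expansion $\sum_\mu p_\mu(y)e^{\mu y}$, with $\mu\in\mathbb C$ and $p_\mu$ polynomials. This means that for every $B$ only finitely many summands fail to be $O(e^{-B|y|})$, and that $V$ minus these summands is $O(e^{-B|y|})$ with all its derivatives. The numbers $\mu$ with $p_\mu\ne0$ are the \emph{exponents} of $V$ at that end. An exponent is \emph{dominant} if its real part is the largest (at $+\infty$) or the smallest (at $-\infty$).

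Let $\cY$ be the algebra of expandable functions whose exponents satisfy $\re\mu<0$ at $+\infty$ and $\re\mu\ge0$ at $-\infty$. Integrating $Q_j'^2=c_jQ_j^2-2F(Q_j)$, we see that for large $|y|$, $Q_j$ is a smooth function of $e^{-k_j|y|}$ with a simple zero at the origin. Hence $g(Q_j)\in\cY$ if $g$ is smooth and $g(0)=0$. Its exponents are nonzero multiples of $k_j$, and its polynomials $p_\mu$ are constants.

A \emph{term at the soliton $j$ with frequency $\la$} is a function
$$
e^{-\la t}\sum_{n=0}^{n_0}t^nV_n(y_j),\qquad V_n\text{ expandable}.
$$
Its exponents are those of the $V_n$. It is \emph{admissible} if all $V_n\in\cY$.

\begin{lem}\label{model}
Let $\re\la>0$, and consider terms at the soliton $j$ with frequency $\la$.
\begin{itemize}
\item[(i)] Exactly one root of
\be\label{char}
\mu^3-c_j\mu=\la
\ee
has $\re\mu\ge0$. It satisfies $\re\mu>\max(k_j,(\re\la)^{1/3})$.
\item[(ii)] If $\cL_jv=g$, each dominant exponent of $v$ is a root of \eqref{char} or an exponent of $g$ at the same end. If $g=0$ and $v\ne0$, then $v$ has at least one exponent at each end.
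\item[(iii)] For each admissible $g$ there is a unique admissible $v$ with $\cL_jv=g$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $\mu=a+ib$ we have
\be\label{repart}
\re(\mu^3-c_j\mu)=a(a^2-3b^2-c_j).
\ee
This gives the lower bound and excludes imaginary roots. The number of roots with $a>0$ is thus independent of $\la$, and it equals one for large real $\la$.

(ii) Suppose that a dominant exponent $\mu$ is not an exponent of $g$. Since $f'(Q_j)$ decays exponentially, the corresponding summand $p(t,y_j)e^{\mu y_j-\la t}$ solves $v_t+v_{xxx}=0$. The part of $p$ of highest degree then gives \eqref{char}. Next, the coefficients $V_n$ are determined, from the highest power of $t$ downwards, by equations
\be\label{ODE}
(V''-c_jV+f'(Q_j)V)'-\la V=G .
\ee
If $g=0$, the top coefficient is a nonzero solution with $G=0$. By Gronwall's lemma it cannot decay faster than every exponential.

(iii) Consider \eqref{ODE} with $G=0$; compare \cite{PW}. By (i), the solutions decaying at $-\infty$ form a line and those decaying at $+\infty$ form a plane. At each end, all other solutions grow exponentially. Let $V$ decay at both ends, so that $-(LV)'=\la V$. Pairing with $Q_j$ and with $L\overline V$ gives $\int VQ_j=0$ and $\int \overline V LV=0$. By \eqref{coer}, $V$ is a multiple of $Q_j'$. Then $\la V=0$, so $V=0$.

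It follows that \eqref{ODE} has a Green function bounded by $Ce^{-\ga|y-y'|}$. For $G\in\cY$ there is therefore exactly one solution of polynomial growth. To expand it, write $V'''-c_jV'-\la V=G-(f'(Q_j)V)'$. If on a half-line the right side is an exponential polynomial up to $O(e^{-B|y|})$, then so is $V$ up to $O(e^{-B'|y|})$, for every $B'<B$. Since $f'(Q_j)=O(e^{-k_j|y|})$, each use of the equation improves the remainder by a factor $e^{-k_j|y|/2}$. So $V$ is expandable, and $V\in\cY$ by (i) and (ii).
\end{proof}

\subsection{An algebra of expansions}
For $K\ge0$, let $\cO_K$ be the space of smooth functions on $\{t\ge1\}$ each of whose derivatives is $O((t+|x|)^ne^{-Kt})$ for some $n$. Let $\cA_K$ be the space of functions $g$ that have an expansion $\sum g_n$ in admissible terms, with frequencies satisfying $K\le\re\la_n\to\infty$, in the sense that
$$
g-\sum_{\re\la_n<K'}g_n\in\cO_{K'}\quad\text{for all }K'.
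$$
Finite sums are allowed, and terms with the same soliton and frequency are grouped together.

If a finite sum of admissible terms lies in $\cO_{K'}$, then all its frequencies have $\re\la\ge K'$. Otherwise, consider those of smallest real part. Letting $t\to\infty$ with $y_1$ fixed shows that the corresponding terms at the soliton $1$ vanish. Fixing $y_2$ then shows the same at the soliton $2$. Thus expansions are unique, and to prove $g\in\cA_K$ it is enough to find a suitable finite sum for each $K'$.

\begin{lem}\label{algebra}
Let $V,W\in\cY$, with $V\sim\sum_bv_b$ at $-\infty$ and $W\sim\sum_aw_a$ at $+\infty$, where $v_b$ has exponent $b$ and $w_a$ has exponent $-a$. Then $V(y_1)W(y_2)\in\cA_0$, with expansion
\be\label{prod}
\sum_aw_a(y_2)\Big[V-\sum_{\re b<\re a}v_b\Big](y_1)+\sum_bv_b(y_1)\Big[W-\sum_{\re a\le\re b}w_a\Big](y_2).
\ee
Consequently $\cA_K\cA_{K'}\subset\cA_{K+K'}$. Moreover, if $g$ is smooth and $g(0)=0$, then
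\be\label{comp}
g(R_1+R_2)-g(R_1)-g(R_2)\in\cA_{k_2d}.
\ee
\end{lem}

\begin{proof}
Since $y_2=y_1+dt$, the summands in \eqref{prod} are admissible terms, at the soliton $1$ with frequency $ad$ and at the soliton $2$ with frequency $bd$. Keep those with $\re a<B$ and $\re b<B$. Their sum differs from $V(y_1)W(y_2)$ by exactly
$$
\Big[V-\sum_{\re b<B}v_b\Big](y_1)\,\Big[W-\sum_{\re a<B}w_a\Big](y_2).
$$
Up to polynomial factors, the two brackets and their derivatives are bounded on $\R$ by $e^{By_1}$ and $e^{-By_2}$. Their product thus lies in $\cO_{Bd}$.

For \eqref{comp}, apply Taylor's formula in each variable to $g(r_1+r_2)-g(r_1)-g(r_2)$, which vanishes on both axes. We obtain a finite sum of products $g_1(r_1)g_2(r_2)$ with $g_1(0)=g_2(0)=0$, plus a smooth multiple of $(r_1r_2)^n$. Here $n$ is arbitrary, and $(R_1R_2)^n\in\cO_{nk_2d}$.
\end{proof}

\subsection{The formal solution}

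\begin{prop}\label{formal}
There is a formal series $\cU=R_1+R_2+\sum v_n$ of admissible terms, invariant under complex conjugation, with frequencies satisfying $k_2d\le\re\la_n\to\infty$, such that
$$
U_K:=R_1+R_2+\sum_{\re\la_n<K}v_n\quad\text{satisfies}\quad S[U_K]\in\cO_K\quad\text{for all }K>0.
$$
\end{prop}

\begin{proof}
Put $\delta:=k_2d/2$ and $\cL v:=v_t+(v_{xx}+(f'(R_1)+f'(R_2))v)_x$. We claim that for $K>0$ and $g\in\cA_K$ there is a finite sum $v\in\cA_K$ of admissible terms with $\cL v+g\in\cA_{K+\delta}$. We work modulo $\cA_{K+\delta}$, so that all sums are finite, and we apply Lemma \ref{model} (iii) three times.

First we remove the terms of $g$ at the soliton $1$ by inverting $\cL_1$. The correction $v^1$ creates the error $(f'(R_2)v^1)_x$. In \eqref{prod} we then have $a\ge k_2$, so this error consists of terms at the soliton $2$.

Next we remove all the terms at the soliton $2$ by inverting $\cL_2$. This creates an error $(f'(R_1)v^2)_x$. Now $b\ge k_1$ in \eqref{prod}, so only the summands $w_a(y_2)f'(R_1)$ with $\re a<k_2/2$ matter. They give terms at the soliton $1$ whose exponents at $-\infty$ have real part larger than $k_2/2$.

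Finally we remove these terms by inverting $\cL_1$. By Lemma \ref{model} (i) and (ii), the exponents of the correction $v^3$ at $-\infty$ obey the same bound. Hence $f'(R_2)v^3\in\cA_{K+\delta}$, and the claim follows.

By \eqref{comp}, $S[R_1+R_2]\in\cA_{2\delta}$. Suppose that $U-R_1-R_2$ is a real finite sum in $\cA_{2\delta}$, and that $S[U]\in\cA_K$ with $K\ge2\delta$. Take $v$ as in the claim for $g=S[U]$, and replace it by its real part. Then
$$
S[U+v]=S[U]+\cL v+\big[f(U+v)-f(U)-(f'(R_1)+f'(R_2))v\big]_x .
$$
By Taylor's formula at $R_1+R_2$ and Lemma \ref{algebra}, the bracket lies in $\cA_{K+2\delta}$. So $S[U+v]\in\cA_{K+\delta}$. Iterating, we obtain $\cU$. Since $U_K$ differs from all late iterates by an element of $\cO_K$, we have $S[U_K]\in\cO_K$.
\end{proof}

\subsection{Behavior near the solitons and away from them}\label{local}
In $\cU$, replace $R_2$ and every term at the soliton $2$ by its expansion at $+\infty$, and group the result by frequency at the soliton $1$. This gives a series $\cU_1$. In the same way, expanding $R_1$ and the terms at the soliton $1$ at $-\infty$ gives a series $\cU_2$. We write
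$$
\cU_j=R_j+\sum_{\re\la\ge k_2d}w_{j,\la},\qquad w_{j,0}:=R_j .
$$
Here $w_{j,\la}$ is a term at the soliton $j$ with frequency $\la$, and each half-plane $\re\la<K$ contains finitely many frequencies. These terms need not be admissible. However, $w_{1,\la}$ decays at $+\infty$, and the exponents of $w_{2,\la}$ at $-\infty$ have $\re\mu\ge0$. Expanding $S[U_K]\in\cO_K$ as $t\to\infty$ with $y_j$ fixed, we find for $\la\neq0$
\be\label{loceq}
\cL_jw_{j,\la}=-\partial_x\sum_{n\ge2}\frac{f^{(n)}(R_j)}{n!}\sum_{\substack{\la^1+\dots+\la^n=\la\\ \la^i\ne0}}w_{j,\la^1}\cdots w_{j,\la^n}.
\ee

A \emph{monomial} is a function $p(t,x)e^{\mu x-\tau t}$, with $p\neq0$ a polynomial. Its frequencies at the two solitons are
\be\label{freq}
\la_j:=\tau-c_j\mu,\qquad\text{so that}\qquad\la_2=\la_1+d\mu .
\ee
We attach to $\cU$ three formal sums of monomials. The \emph{left} series $\cU^\ell$ is obtained by expanding all the terms, including $R_1$ and $R_2$, at $-\infty$. The \emph{right} series $\cU^r$ is obtained by expanding them at $+\infty$. The \emph{middle} series $\cU^m$ is obtained by expanding the terms at the soliton $1$ at $-\infty$, and those at the soliton $2$ at $+\infty$. By construction:
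\begin{itemize}
\item the expansions of $w_{1,\la}$ at $-\infty$ and $+\infty$ are the parts of $\cU^m$ and $\cU^r$ with $\la_1=\la$;
\item the expansions of $w_{2,\la}$ at $-\infty$ and $+\infty$ are the parts of $\cU^\ell$ and $\cU^m$ with $\la_2=\la$.
\end{itemize}
In particular, all the monomials of $\cU^m$ and $\cU^r$ have $\re\la_1\ge0$.

\begin{lem}\label{structure}
The following properties hold.
\begin{itemize}
\item[(a)] The exponents of $w_{2,\la}$ at $-\infty$ satisfy $\re\mu\ge(\re\la)^{1/3}$.
\item[(b)] If $\la\ne0$ and $w_{2,\la}\ne0$, then $\re\la\ge k_1d$.
\item[(c)] For $\la=k_2d$ one has $w_{1,\la}=e^{-\la t}W(y_1)$. The function $W$ is real, solves \eqref{ODE} with $j=1$ and $G=0$, and decays at $+\infty$. At $-\infty$ it satisfies $W=\alpha e^{-k_2y}+o(1)$, with $\alpha\ne0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We argue by induction on $\re\la$. The cube root is subadditive, so the exponents of the right side of \eqref{loceq} obey the bound. Lemma \ref{model} (i) and (ii) give it for $w_{2,\la}$.

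(b) Take such a $\la$ with smallest real part. Then $\cL_2w_{2,\la}=0$, so $w_{2,\la}$ is not admissible, by Lemma \ref{model} (iii). A dominant exponent $\mu$ at $+\infty$ is therefore a root of \eqref{char} with $\re\mu>0$. The corresponding monomial of $\cU^m$ has $\la_1=\mu^3-c_1\mu$. As $\re\la_1\ge0$, \eqref{repart} gives $\re\mu\ge k_1$. Then $\re\la\ge k_1d$ by \eqref{freq}.

(c) By \eqref{loceq}, $\cL_1w_{1,\la}=0$. The monomials of $w_{1,\la}$ at $-\infty$ have $\la_2=d(k_2+\mu)$. The one with $\la_2=0$ is the leading summand $\alpha e^{-k_2y_2}$ of $R_2$. By (b), all the others have $\re\mu\ge k_1-k_2>0$. If $w_{1,\la}$ had positive degree in $t$, its top coefficient would be a solution of \eqref{ODE} with $G=0$ decaying at both ends. This is impossible.
\end{proof}

By (a), $\cU^\ell$ has no monomial with $\re\mu=0$. For such monomials $\re\la_1=\re\la_2$, so their cancellation already takes place in each $U_K$. Hence $U_K$ and its derivatives are bounded by $Ct^ne^{-\ga\operatorname{dist}(x,[c_2t,c_1t])}$. We use this bound for $|x|\ge C't$, with $C'$ large, and Proposition \ref{formal} for $|x|\le C't$. We obtain, for $t\ge1$ and every derivative $\partial$ in $(t,x)$ of order $\geq0$,
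\be\label{approx}
\|S[U_K](t)\|_{H^1}\le Ce^{-(K-1)t},\qquad\|\partial(U_K-R_1-R_2)(t)\|_{H^1}\le Ce^{-\ga t}.
\ee

\section{Stability and spatial tails of a pure 2-soliton}\label{sec3}

\subsection{Asymptotics for large time}
The series $\cU$ describes any solution that converges to the two solitons.

\begin{prop}\label{close}
Let $u$ satisfy the conditions of Definition \ref{pure} as $t\to+\infty$, with $Q_j^+=Q_j$. After a translation of $u$ in $(t,x)$, for every $K\ge2$ and $t\ge1$,
$$
\|u(t)-U_K(t)\|_{H^1}\le C_Ke^{-(K-1)t}.
$$
\end{prop}

The proof adapts the uniqueness argument of Martel \cite{Martel}; see also \cite[Lemma 2.1]{LY}. It is given in Appendix \ref{app}.

We will use Kato's identity \cite{Kato} in the following form. Let $\Phi$ be real and smooth, with values in $\bigcap_sH^s$. Put $z:=u-\Phi$ and
\be\label{NG}
N:=f(\Phi+z)-f(\Phi),\qquad N_2:=N-f'(\Phi)z,\qquad G:=F(\Phi+z)-F(\Phi)-f(\Phi)z .
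\ee
Then $|Nz|+|N_2|+|G|\le Cz^2$ and $z_t+(z_{xx}+N)_x=-S[\Phi]$. If $h(t,x)$ is bounded with its derivatives,
\be\label{Kato}
\frac d{dt}\frac12\int hz^2=\frac12\int(h_t+h_{xxx})z^2+\int h_x\Big(Nz-G-\frac32z_x^2\Big)-\int h\Phi_xN_2-\int hzS[\Phi].
\ee

\subsection{Comparison of the tails}
Let $u$ be a pure 2-soliton, translated as in Proposition \ref{close}, and let $\cU$ be the series built on $Q_1^+,Q_2^+$. The function
$$
\check u(t,x):=u(t_0-t,x_0-x)
$$
is also a pure 2-soliton. For suitable $(t_0,x_0)$ it satisfies the estimate of Proposition \ref{close}, with the series $\check\cU$ built on $Q_1^-,Q_2^-$.

\begin{prop}\label{tails}
As formal sums of monomials,
$$
\cU^\ell(t,x)=\check\cU^r(t_0-t,x_0-x),\qquad\cU^r(t,x)=\check\cU^\ell(t_0-t,x_0-x).
$$
\end{prop}

\begin{proof}
By symmetry it suffices to prove the first identity. Write $y:=y_2$, fix $\Gamma>0$, and put $\|v\|_\Gamma:=\|e^{-\Gamma y}v\|_{L^2}$. The bounded weights $h_n:=(e^{2\Gamma y}+1/n)^{-1}$ increase to $e^{-2\Gamma y}$ as $n\to\infty$. They are decreasing in $y$, and $|h_n'|+|h_n'''|\le Ch_n$ uniformly in $n$. Suppose that $|\Phi_x|\le B$. Then \eqref{Kato} gives, for $t<t'$,
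\be\label{gron}
\|h_n^{1/2}z(t)\|_{L^2}\le e^{C_0(t'-t)}\|h_n^{1/2}z(t')\|_{L^2}+\int_t^{t'}e^{C_0(s-t)}\|S[\Phi](s)\|_\Gamma\,ds,
\ee
where $C_0$ depends only on $\Gamma$, $B$, $c_2$ and $f$.

\smallskip\noindent{\bf 1. An approximate solution on the left.}
Let $K>(\Gamma+1)^3$ be large, and put $\Psi:=R_2+\sum_{0<\re\la<K}w_{2,\la}$. This function is defined for all $t\in\R$. Expand $f(\Psi)$ around $R_2$ by Taylor's formula. By \eqref{loceq}, the products whose total frequency has real part less than $K$ cancel in $S[\Psi]$. By Lemma \ref{structure} (a), the other products have exponents with $\re\mu\ge K^{1/3}$ at $-\infty$. The Taylor remainder decays as fast as we wish, as $t\to+\infty$ and as $y\to-\infty$, if its order is large. Hence for $y\le1$,
\be\label{SPsi}
|S[\Psi]|\le Ce^{(\Gamma+1)y}e^{-(K-1)t}\quad(t\ge0),\qquad|S[\Psi]|\le Ce^{(\Gamma+1)y}e^{C|t|}\quad(t\le0).
\ee
Moreover, $U_K-\Psi$ is the sum of the remainders of the expansions at $-\infty$ of $R_1$ and of the terms of $U_K$ at the soliton $1$. For $y\le1$ and $t\ge1$ it is therefore $O(e^{\ga y}e^{-(K-1)t})$, with its derivatives.

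\smallskip\noindent{\bf 2. The tail at a fixed time.}
Let $\zeta$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Take $\Phi:=\zeta(y)\Psi+(1-\zeta(y))U_K$. By Step 1, \eqref{approx} and Proposition \ref{close},
$$
\|z(t)\|_{L^2}+\|S[\Phi](t)\|_\Gamma\le Ce^{-(K-1)t}\qquad(t\ge1).
$$
For $t\ge T=T(K)$ we have $|\Phi_x|\le B$, with $B$ independent of $K$. We can thus fix $K$ so that $K-1>C_0$. In \eqref{gron} let $t'\to\infty$, and then $n\to\infty$. This gives $\|z(T)\|_\Gamma<\infty$.

\smallskip\noindent{\bf 3. The tail at earlier times.}
For $t\le T$ take instead $\Phi:=\zeta(y+\sigma(T-t))\Psi$. For $y\le1$, $\Psi$ and its derivatives are $O(e^{C|t|+\ga y})$. So if $\sigma$ is large, $\Phi$ is bounded with its derivatives. By \eqref{SPsi}, $\|S[\Phi](t)\|_\Gamma\le Ce^{C|t|}$. By Step 2 and \eqref{gron} with $t'=T$, we get $\|u(t)-\Phi(t)\|_\Gamma\le Ce^{C|t|}$.

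Let $\Pi$ be the sum of the monomials of $\cU^\ell$ with $\re\mu\le\Gamma$. By Lemma \ref{structure} (a) this sum is finite, and $\|e^{-\Gamma y}(\Psi-\Pi)\|_{L^2(y<0)}\le Ce^{C|t|}$. For $v>\max(\sigma,d)$ let $I_t:=\{vt<y<vt+1\}$. We have shown that
\be\label{window}
\|u(t)-\Pi(t)\|_{L^2(I_t)}\le Ce^{-(\Gamma v-C_1)|t|}\quad\text{as }t\to-\infty,
\ee
with $C_1$ independent of $v$.

\smallskip\noindent{\bf 4. Conclusion.}
For $\check u$, the interval $I_t$ lies to the right of the fast soliton, at distance $(v-d)|t|+O(1)$. Apply Proposition \ref{close} to $\check u$. It shows that on $I_t$, up to $O(e^{-\Gamma v|t|})$, $u$ equals a finite part $\Pi'$ of $\check\cU^r(t_0-t,x_0-x)$. We may include in $\Pi'$ any given monomial of this series. So $\Pi-\Pi'$ also obeys the bound \eqref{window}.

In the variables $t$ and $\xi=y-vt\in(0,1)$, a monomial reads $p(t,\xi)e^{\mu\xi}e^{(v\mu-\la_2)t}$. Distinct monomials give distinct pairs $(\mu,v\mu-\la_2)$, so they cannot cancel one another. Each monomial of $\Pi-\Pi'$ thus satisfies $v\re\mu-\re\la_2\ge\Gamma v-C_1$. Letting $v\to\infty$, we see that the two series have the same monomials with $\re\mu<\Gamma$. Since $\Gamma$ is arbitrary, they are equal.
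\end{proof}

\subsection{Transparency of the fast soliton}
Let $Q$ be a soliton of speed $c=k^2$, and let $0<\ka<k$. Define $\la$, $\nu\in(0,k)$ and $\mu_*$ by
\be\label{roots}
\la:=\ka(c-\ka^2),\qquad\ka^2+\ka\nu+\nu^2=c,\qquad\mu_*:=\ka+\nu .
\ee
The roots of $\mu^3-c\mu=\la$ are $-\ka$, $-\nu$ and $\mu_*$. We have $\mu_*>k$ and $(\mu_*+\ka)^2=4c-3\nu^2$, and likewise with $\ka$ and $\nu$ exchanged. Therefore
\be\label{gaps}
|\ka-\nu|<k,\qquad k<\mu_*+\ka<2k,\qquad k<\mu_*+\nu<2k .
\ee
In particular, no two roots differ by a nonzero multiple of $k$.

\begin{defn}
The soliton $Q$ is \emph{transparent at $\ka$} if the equation
\be\label{Weq}
(W''-cW+f'(Q)W)'=\la W
\ee
has a real solution whose expansions at $\pm\infty$ have the form
\be\label{transp}
W\sim e^{-\ka y}\sum_{n\ge0}\alpha_n^\pm e^{-nk|y|},\qquad\alpha_n^\pm\in\R,\quad\alpha_0^\pm\ne0 .
\ee
\end{defn}

The next result holds for every $f$ satisfying \eqref{surf}.

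\begin{prop}\label{necessary}
If there is a pure 2-soliton of speeds $c_1,c_2$, then $Q_1^+$ and $Q_1^-$ are transparent at $\sqrt{c_2}$.
\end{prop}

\begin{proof}
By symmetry we only consider $Q=Q_1^+$. Here $k=k_1$, $\ka=k_2$ and $\la=k_2d$. Let $W$ be given by Lemma \ref{structure} (c). Note that the reflection in Proposition \ref{tails} changes the signs of $\mu$, $\la_1$ and $\la_2$, and preserves the degree of the polynomial factor.

Suppose that $-\nu$ is an exponent of $W$ at $+\infty$. Then $\cU^r$ has a monomial with $\la_1=k_2d$ and $\la_2=d(k_2-\nu)$. Its reflection belongs to $\check\cU^\ell$ and has $\la_2=d(\nu-k_2)<k_1d$. By Lemma \ref{structure} (b) this frequency is zero, and the monomial comes from the slow soliton itself. So $\nu=\ka$, and the polynomial factor is a constant.

Suppose now that $\mu_*$ is an exponent of $W$ at $-\infty$. Then $\cU^m$ has a monomial with $\la_1=k_2d$ and $\la_2=\la':=d(k_2+\mu_*)$, so $w_{2,\la'}\ne0$. By \eqref{gaps}, $\la'<2k_1d$. Hence $\cL_2w_{2,\la'}=0$, by \eqref{loceq} and Lemma \ref{structure} (b). By Lemma \ref{model}, $w_{2,\la'}$ has at $-\infty$ an exponent which is the root of $\mu^3-c_2\mu=\la'$ with $\re\mu\ge0$. This root is $\mu_*$. Thus $\cU^\ell$ has a monomial with $\la_1=k_2d>0$. Its reflection is a monomial of $\check\cU^r$ with $\la_1<0$, which is impossible.

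Together with Lemma \ref{structure} (c), this shows that at either end no root other than $-\ka$ is an exponent of $W$. It also shows that if $-\ka$ is a double root, its polynomial factor is constant. Now split the exponents at one end into classes modulo $k\mathbb Z$. Multiplication by $f'(Q)$ preserves the classes, so the leading exponent of each class is a root, and the leading summand solves $W'''-cW'=\la W$. Hence only the class of $-\ka$ occurs, and it does occur since $W\ne0$. By \eqref{gaps}, its other exponents are not roots, so their polynomial factors are constants too. This is \eqref{transp}.
\end{proof}

\section{Rigidity of transparent solitons}\label{sec4}

In this section $Q$ is a stable soliton of speed $c=k^2$, and we keep the notation \eqref{roots}. Replacing $f(s)$ by $-f(-s)$ changes $Q$ into $-Q$ and $q_f(s)$ into $q_f(-s)$. So we may assume $Q>0$. We put
$$
q(y):=q_f(Q(y)),\qquad\sigma:=\Big(\frac1Q\Big)'=-\frac{Q'}{Q^2}.
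$$
The function $q$ is even and $O(e^{-3k|y|})$, and $\sigma$ has the sign of $y$.

\subsection{Removing the soliton}
The next lemma comes from taking $Q$ as the independent variable in \eqref{Weq} and using the classical covariance of the third derivative under M\"obius maps (Bol's lemma), here $Q\mapsto1/Q$. We give a direct verification.

\begin{lem}\label{conj}
{\rm(i)} The equation $\omega''=(c-q)\omega$ has a solution that is positive on $\R$.

{\rm(ii)} If $Q$ is transparent at $\ka$, there is a real solution of
\be\label{chi}
\chi'''-(c-q)\chi'+\la\chi=0
\ee
such that, for some $a_\pm\ne0$,
\be\label{chias}
\chi(y)=a_\pm e^{\ka y}\big(1+O(e^{-3k|y|})\big)\quad\text{as }y\to\pm\infty .
\ee
These asymptotics may be differentiated.
\end{lem}

\begin{proof}
The function $s:=1/Q$ satisfies $s'^2=cs^2-2s^4F(1/s)$. Hence $s''=cs-4s^3F(1/s)+s^2f(1/s)$. One more derivative gives
\be\label{sigma}
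\sigma''=(c-q)\sigma .
\ee

(i) From $LQ'=0$ and $L\Lambda Q=-Q$ we get $Q'(\Lambda Q)'-Q''\Lambda Q=\frac12Q^2$. Define
$$
\omega:=2\Lambda Q-4\sigma\int_y^\infty Q\Lambda Q .
$$
Then $(\omega/\sigma)'=-1/\sigma^2$ for $y\ne0$. So $\omega'\sigma-\omega\sigma'=-1$ on $\R$. It follows that $\omega$ solves \eqref{sigma} and that $\omega(0)\ne0$. The quotient $\omega/\sigma$ decreases on each half-line. It tends to $0$ at $+\infty$, and to $-4\int_\R Q\Lambda Q<0$ at $-\infty$. It thus has the sign of $y$, and $\omega>0$.

(ii) Let $W$ satisfy \eqref{Weq} and \eqref{transp}, and put
$$
\phi:=\frac1\la\big(W''-cW+f'(Q)W\big),\qquad w:=W'Q'-WQ'',\qquad Z:=\frac{2w}Q-\la\phi .
$$
Then $\phi'=W$ and $w'=\la\phi Q'$. For $y\ne0$ we compute in turn
$$
\frac{Z'}\sigma=2w-2\la Q\phi+\frac{\la Q^2W}{Q'},\qquad\sigma^2\Big(\frac{Z'}\sigma\Big)'=\frac{\la w}{Q^2},\qquad\Big(\frac w{Q^2}\Big)'=\sigma Z .
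$$
So $(Z''\sigma-Z'\sigma')'=\la\sigma Z$. By \eqref{sigma} and continuity, $Z'''-(c-q)Z'=\la Z$ on $\R$.

The function $Z$ has expansions of the form \eqref{transp}, with leading coefficients $-(k\mp\ka)^2\alpha_0^\pm\ne0$. Its coefficients with $n=1,2$ vanish, because $q=O(e^{-3k|y|})$ and $-\ka\mp nk$ is not a root of $\mu^3-c\mu=\la$. We take $\chi(y):=Z(-y)$.
\end{proof}

\subsection{The comparison argument}

\begin{prop}\label{rigid}
Suppose that for some $y_0\in[0,\infty]$ we have $q\ge0$ for $|y|>y_0$ and $q\le0$ for $|y|<y_0$. If $Q$ is transparent at some $\ka\in(0,k)$, then $q\equiv0$.
\end{prop}

\begin{proof}
Let $\chi$ be given by Lemma \ref{conj}, normalized by $a_+=1$. Put $\eta:=\chi'-\ka\chi$. Then
\be\label{eta}
\eta''+\ka\eta'-\nu\mu_*\eta=-q\chi',\qquad\eta=O(e^{\ka y-3k|y|}).
\ee
Let $g(y):=(e^{\nu y}-e^{-\mu_*y})/(\nu+\mu_*)$, which has the sign of $y$. By \eqref{gaps}, at each end $\eta$ is negligible compared with both $e^{\nu y}$ and $e^{-\mu_*y}$. Therefore
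\be\label{volt}
\eta(y)=\int_y^\infty g(y-s)(q\chi')(s)\,ds=-\int_{-\infty}^yg(y-s)(q\chi')(s)\,ds .
\ee
We will use the fact that a linear system $X'=\mathcal M(y)X$, whose off-diagonal coefficients are nonnegative, preserves the cones $\{X\ge0\}$ and $\{X\le0\}$ as $y$ increases.

\smallskip\noindent{\bf 1. Critical points.}
We claim that there is no $y_1$ with $\chi(y_1)\ge0$, $\chi'(y_1)=0$ and $\chi''(y_1)\ge0$. With $\omega$ from Lemma \ref{conj}, the vector $X:=(\chi,\,-\chi'/\omega,\,\chi''\omega-\chi'\omega')$ satisfies
$$
X_1'=-\omega X_2,\qquad X_2'=-\omega^{-2}X_3,\qquad X_3'=-\la\omega X_1 .
$$
At such a point $X\ge0$, and so $X\ge0$ for all $y\le y_1$. This contradicts $\chi\chi'>0$ near $-\infty$.

\smallskip\noindent{\bf 2. The right outer region.}
If $y_0<\infty$, then
\be\label{right}
\chi'>0\quad\text{and}\quad\eta\le0\qquad\text{on }[y_0,\infty).
\ee
Indeed, let $y_1\ge y_0$ be minimal with $\chi'>0$ on $(y_1,\infty)$. By \eqref{volt}, $\eta\le0$ on $[y_1,\infty)$. So $e^{-\ka y}\chi$ is nonincreasing there, and $\chi\ge e^{\ka y}$. If $\chi'(y_1)=0$, then $\chi''(y_1)\ge0$, against Step 1. Hence $\chi'(y_1)>0$ and $y_1=y_0$.

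\smallskip\noindent{\bf 3. Comparison with the reflected solution.}
Put $\tilde\chi(y):=\chi(-y)/a_-$. Since $q$ is even, $\tilde\chi$ solves \eqref{chi} with $-\la$ in place of $\la$. The left side of the following identity thus has zero derivative, and its value is found at $+\infty$:
\be\label{conc}
\chi''\tilde\chi'-\chi'\tilde\chi''+\la\chi\tilde\chi=\la-2\ka^3 .
\ee
(A pairing with a reflected solution is also used in \cite{LY}, to exchange the two decay exponents.) We claim that
\be\label{claimD}
\text{if }\chi'>0\text{ and }\eta\le0\text{ on }[y_1,\infty),\text{ then }D:=\tilde\chi-\frac1\chi\text{ satisfies }D\ge0\ge D'\text{ there.}
\ee
On such an interval $0<\chi'\le\ka\chi$, and \eqref{conc} gives
\be\label{Deq}
\Big(\frac{D'}{\chi'}\Big)'=PD+H,\qquad P:=\frac{\la\chi}{\chi'^2}>0,\qquad H:=\frac{2(\ka^3\chi^3-\chi'^3)}{\chi^3\chi'^2}\ge0 .
\ee
By \eqref{chias}, $D$ and $D'$ are $O(e^{-ry})$ at $+\infty$, with $r:=\ka+3k$. Integrating twice,
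$$
D(y)=\int_y^\infty(\chi(s)-\chi(y))(PD+H)(s)\,ds .
$$
The operator acting on $D$ in this formula has a nonnegative kernel. For the norm $\sup_{y\ge Y}e^{ry}|D(y)|$, its norm tends to $(c-\ka^2)/(r(r+\ka))<1$ as $Y\to\infty$. By a Neumann series, $D\ge0$ for large $y$. Then $-D'/\chi'=\int_y^\infty(PD+H)\ge0$ for large $y$. By \eqref{Deq}, the pair $(D,-D'/\chi')$ remains nonnegative as $y$ decreases. This proves \eqref{claimD}.

\smallskip\noindent{\bf 4. The left outer region.}
Let $y_0<\infty$. By \eqref{right} and \eqref{claimD}, $\tilde\chi'\le-\chi'/\chi^2<0$ on $[y_0,\infty)$. With the second formula in \eqref{volt}, we obtain
\be\label{left}
\chi'/a_->0\quad\text{and}\quad\eta/a_-\le0\qquad\text{on }(-\infty,-y_0].
\ee

\smallskip\noindent{\bf 5. The inner region.}
We claim that $\chi'$ has no zero. Otherwise let $y_1$ be the first one. By \eqref{right} and \eqref{left}, $|y_1|<y_0$. The vector $X:=(\chi',\eta,\eta')/a_-$ satisfies
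$$
X_1'=\ka X_1+X_3,\qquad X_2'=X_3,\qquad X_3'=-qX_1+\nu\mu_*X_2-\ka X_3 .
$$
Since $\chi/a_-$ increases from $0$ on $(-\infty,y_1)$, at $y_1$ we have $X_1=0$, $X_2<0$ and $X_3\le0$. As $q\le0$ on $(y_1,y_0)$, it follows that $X\le0$ and $X_2\le X_2(y_1)<0$ there. If $y_0=\infty$, this contradicts $\eta\to0$. If $y_0<\infty$, then $\chi'(y_0)\neq0$ by \eqref{right}, so $\chi'\eta>0$ at $y_0$. This contradicts \eqref{right}.

Hence $\chi'>0$ on $\R$, and $a_->0$. By \eqref{eta}, $\eta$ has no positive maximum in $(-y_0,y_0)$. At the ends of this interval it is nonpositive, or it tends to zero. So $\eta\le0$ on $\R$.

\smallskip\noindent{\bf 6. Conclusion.}
Now \eqref{claimD} applies with any $y_1$, so $D$ is nonnegative and nonincreasing on $\R$. At $-\infty$, both $\tilde\chi$ and $1/\chi$ equal $a_-^{-1}e^{-\ka y}(1+O(e^{3ky}))$, so $D\to0$. Thus $D\equiv0$. By \eqref{Deq}, $H\equiv0$, that is, $\eta\equiv0$. Finally \eqref{eta} gives $q\equiv0$.
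\end{proof}

\section{Proof of the main results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By Proposition \ref{necessary}, $Q$ is transparent at $\sqrt{c_2}$. The function $Q(y)/A$ decreases from $1$ to $0$ as $|y|$ increases. So \eqref{H} is the sign hypothesis of Proposition \ref{rigid}. Hence $q_f$ vanishes between $0$ and $A$. By \eqref{qf2} so does $f^{(4)}$, and \eqref{surf} gives $f(s)=as^2+bs^3$ there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SMALL}]
In both cases $f^{(4)}$ does not change sign on some interval $(0,s_0)$, and it vanishes identically on no interval $(0,s)$. The height of the positive soliton of speed $c$ is the first positive zero of $cs^2-2F(s)$. It tends to $0$ with $c$. We choose $c_0$ so that this height is less than $s_0$ for $c<c_0$, and we apply Theorem \ref{MAIN} and Remark \ref{remsign}.

We note that \eqref{stab} is no restriction here: for $m\le4$ it holds for all small $c$, see \cite{MM2,Mu}.
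\end{proof}

\begin{proof}[Proof of Corollary \ref{MODEL}]
By \eqref{qf2}, in the first case $q_f$ is a nonzero multiple of $s^{p-1}$. So \eqref{H} holds for every $A\ne0$, with $\theta_0=0$ or $1$. In the second case $q_f(s)=\alpha s^{p-1}-\beta s^{r-1}$ with $\alpha,\beta>0$, and \eqref{H} holds for every $A>0$. In neither case is $f$ a cubic polynomial on an interval.
\end{proof}

\appendix
\section{Proof of Proposition \ref{close}}\label{app}

\subsection{Exponential convergence}
By the usual modulation argument (see \cite{MMT}), for large $t$ we may take $\rho_j$ of class $C^1$ and such that, with $\tilde R_j:=Q_j(\cdot-\rho_j)$ and $\epsilon:=u-\tilde R_1-\tilde R_2$,
\be\label{mod}
(\epsilon,\partial_x\tilde R_j)=0,\qquad\|\epsilon\|_{H^1}\to0,\qquad|\rho_j'-c_j|\le C\|\epsilon\|_{L^2}+Ce^{-\ga(\rho_1-\rho_2)}.
\ee
In particular $\rho_j=c_jt+o(t)$. Let $\bar c:=\frac12(c_1+c_2)$ and, for $B$ large,
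$$
\psi=\psi_1:=\frac2\pi\arctan e^{(x-\bar ct)/B},\qquad\psi_2:=1-\psi_1 .
$$
Let $M_j(t)$ and $E_j(t)$ be the mass and energy of $u$ computed with the weight $\psi_j$. For smooth solutions,
\begin{align*}
M_1'&=\int\Big[-\frac32u_x^2-\frac{\bar c}2u^2+uf(u)-F(u)\Big]\psi_x+\frac12\int u^2\psi_{xxx},\\
E_1'&=\int\Big[-\frac12(u_{xx}+f(u))^2-u_{xx}^2+f'(u)u_x^2-\frac{\bar c}2u_x^2+\bar cF(u)\Big]\psi_x+\frac12\int u_x^2\psi_{xxx}.
\end{align*}
We have $|\psi_{xxx}|\le B^{-2}\psi_x$. For $|x-\bar ct|\le dt/4$ and $t$ large, $u$ is uniformly small. Elsewhere $\psi_x\le Ce^{-\ga t}$. So for each $\vartheta>0$, $(E_1+\vartheta M_1)'\le Ce^{-\ga t}$ for large $t$. The integrated inequality extends to $H^1$ solutions by approximation.

Put $m_j:=M_j-M(Q_j)$ and $e_j:=E_j-E(Q_j)$. These quantities tend to zero, and $m_1+m_2=e_1+e_2=0$ by conservation. Integrating from $t$ to $\infty$, we get
\be\label{mono}
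e_2+\vartheta m_2\le Ce^{-\ga t}\qquad\text{for }\vartheta=c_2/2,\ c_2,\ 2c_2 .
\ee

Let $n_j^2:=\int(\epsilon_x^2+\epsilon^2)\psi_j$. Expanding around $\tilde R_j$ gives
\begin{align*}
m_j&=(\epsilon,\tilde R_j)+O(n_j^2+e^{-\ga t}),\\
e_j+c_jm_j&=\frac12\int\big(\epsilon_x^2+c_j\epsilon^2-f'(\tilde R_j)\epsilon^2\big)\psi_j+o(n_j^2)+O(e^{-\ga t}).
\end{align*}
Apply \eqref{coer} to $\epsilon\sqrt{\psi_j}$, and use $|\partial_x\psi_j|\le C\psi_j/B$. For $B$ and $t$ large we obtain
\be\label{nj}
n_j^2\le C(e_j+c_jm_j)+Cm_j^2+Ce^{-\ga t},\qquad|e_j+c_jm_j|\le C(n_j^2+e^{-\ga t}).
\ee
The cases $\vartheta=c_2/2$ and $\vartheta=2c_2$ of \eqref{mono} now give $|m_2|\le C(n_2^2+e^{-\ga t})$. The case $\vartheta=c_2$ then gives $n_2^2\le Ce^{-\ga t}$. Thus $m_2$ and $e_2$ are exponentially small, and so are $m_1$ and $e_1$. By \eqref{nj}, $n_1^2\le Ce^{-\ga t}$.

By \eqref{mod}, $\rho_j-c_jt$ converges exponentially. Since $c_1\ne c_2$, a translation in $(t,x)$ makes both limits zero. Then $\|u-R_1-R_2\|_{H^1}\le Ce^{-\ga t}$.

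\subsection{Improvement of the rate}
Take $\Phi:=U_K$ in \eqref{NG}, and put $\beta:=K-1$. By \eqref{approx} and the previous step, $\|z\|_{H^1}\le Ce^{-\ga_0t}$ for some $\ga_0\in(0,\beta)$. Define
$$
n(t):=\sup_{s\ge t}e^{\ga_0(s-t)}\|z(s)\|_{H^1},\qquad\text{so that}\quad n(s)\le e^{-\ga_0(s-t)}n(t)\quad(s\ge t).
$$
Let $\phi_1,\phi_2$ be smooth functions of $x/t$ with $\phi_1^2+\phi_2^2=1$, such that $\phi_1=1$ for $x/t\ge c_1-d/3$ and $\phi_2=1$ for $x/t\le c_2+d/3$. Put
$$
h:=c_1\phi_1^2+c_2\phi_2^2,\qquad\mathcal F:=\int\Big(\frac12z_x^2-G+\frac12hz^2\Big).
$$
We have $\frac d{dt}\int(\frac12z_x^2-G)=\int(z_{xx}+N)S[\Phi]-\int\Phi_tN_2$. Adding \eqref{Kato},
$$
\mathcal F'=-\int(\Phi_t+h\Phi_x)N_2+O\big(t^{-1}\|z\|_{H^1}^2+e^{-\beta t}\|z\|_{H^1}\big).
$$
By \eqref{approx}, $|\Phi_t+h\Phi_x|\le Ce^{-\ga t}$. Integrating from $t$ to $\infty$, we find $|\mathcal F|\le C(t^{-1}n^2+e^{-\beta t}n)$.

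Let $L_j:=-\partial_x^2+c_j-f'(R_j)$. For $\varphi=R_j$ or $\varphi=\partial_xR_j$, the equation of $z$ gives
\be\label{proj}
\frac d{dt}(z,\varphi)=-(L_jz,\varphi_x)+O(e^{-\ga t}n+e^{-\beta t}).
\ee
For $\varphi=R_j$ the first term vanishes. Hence $|(z,R_j)|\le C(e^{-\ga t}n+e^{-\beta t})$.

Write $z=z^\perp+\sum_jb_j\partial_xR_j$, with $(z^\perp,\partial_xR_j)=0$. Since $L_j\partial_xR_j=0$,
$$
2\mathcal F=\sum_j\big(L_j(\phi_jz^\perp),\phi_jz^\perp\big)+O(t^{-1}n^2).
$$
By \eqref{coer}, $\|z^\perp\|_{H^1}^2\le C(t^{-1}n^2+e^{-\beta t}n+e^{-2\beta t})$. So for any $\delta>0$ and $t$ large, $\|z^\perp\|_{H^1}\le\delta n+C_\delta e^{-\beta t}$.

In \eqref{proj} with $\varphi=\partial_xR_j$, we may replace $L_jz$ by $L_jz^\perp$. Integrating, we bound $b_j$ in the same way, and thus $\|z\|_{H^1}\le C\delta n+C_\delta e^{-\beta t}$. Taking the weighted supremum gives $n\le C\delta n+C_\delta e^{-\beta t}$. For $\delta$ small we conclude that $n\le Ce^{-\beta t}$. \qed

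\end{document}
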